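\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\fH}{\mathfrak H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\begin{document}

\title{Magnetic modular forms have many poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A meromorphic modular form is magnetic if its anti-derivative has a Fourier expansion with bounded denominators. Broadhurst and Zudilin, who found the first example, ascribed this property to the presence of poles. Here we show that poles are needed in quantity: if a non-trivial magnetic form has its poles at CM points, then their number, weighted by their discriminants, is at least proportional to the index of the group. We deduce a finiteness theorem for magnetic forms. We also obtain a converse to their construction by theta lifts, at those large prime levels where the relevant newforms are Galois conjugate.
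\end{abstract}

\maketitle

\section{Introduction}

Derivatives of modular forms are rarely modular. The classical exception is due to Bol: if $F$ is a meromorphic modular form of weight $2-k$, where $k\ge2$, and
$$
\partial=\frac1{2\pi i}\,\frac{\d}{\d\tau}=q\,\frac{\d}{\d q},\qquad q=e^{2\pi i\tau},
$$
then $\partial^{k-1}F$ is modular of weight $k$. We call such forms \emph{exact}. When $F$ has integer coefficients, the $n$th coefficient of $\partial^{k-1}F$ is plainly divisible by $n$.

While studying a double integral from the theory of Hall plates, Broadhurst and Zudilin \cite{BZ} met a form of weight 4 that is not exact and yet appeared to share this divisibility. In a suitable normalisation it lives on $\Gamma_0(8)$, has two double poles, both at CM points, and equals
$$
q-132q^3+5630q^5-\dotsb=\partial\,(q-44q^3+1126q^5-\dotsb).
$$
Li and Neururer \cite{LN} proved the divisibility by means of a theta lift. A form $\sum_{n\ne0}a_nq^{n/N}$ is now called \emph{magnetic} if the $a_n/n$ are algebraic numbers with bounded denominators. Many more examples have been constructed \cite{PZ,LS,Zh}. B\"onisch, Duhr and Maggio \cite{BDM} conjecture that a magnetic form has residues at CM points only, and that a form with residues of the right shape is magnetic precisely when its periods vanish. Once the residues do have that shape, however, we know of no theorem that rules out a magnetic form with those residues.

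Poles were identified in \cite{BZ} as what makes the phenomenon possible, and the absence of holomorphic magnetic forms is recorded as a folklore conjecture in \cite{PZ}. In this note we ask how many poles it takes. We prove that a non-exact magnetic form of weight $k$, on a congruence subgroup of index $\mu$ and with poles at CM points, satisfies
\begin{equation}
\sum_z\frac{|d_z|}{h(d_z)}\ge c_1k^{-8}\mu.
\label{main}
\end{equation}
Here $z$ runs through the inequivalent poles, $d_z$ is the discriminant of $z$, $h(d_z)$ is its class number, and $c_1>0$ is an absolute constant. The linear growth in $\mu$ is best possible. It follows that examples like the original one, with rational coefficients and few CM poles, occur on finitely many groups in each weight. The Galois and Hecke actions then allow us to treat forms with any number of poles; we do so at prime level in Section~\ref{sec:prime}.

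The closest earlier work is the recent proof by Wang, Yi and Zhang \cite{WYZ} that a positive proportion of primes are ordinary for the discriminant $\Delta$, which starts from a remark in \cite[\S15.5]{CDT}. Our argument shares its skeleton with theirs. One keeps the odd Fourier coefficients, forms polynomials in the anti-derivative and a quasi-modular function, and plays 2-adic divisibility against size. What is new here is the treatment of poles, which make the coefficients grow exponentially, and the simultaneous use of a third of all cusps, which makes the estimates uniform in the level.

\section{Preliminaries}
\label{sec:pre}

By a \emph{form} we mean a modular form on a congruence subgroup that is meromorphic in the upper half-plane $\fH$ and at the cusps. We write $f|\gamma$ for the slash action in the weight of $f$, put $T=\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$, and let $\mu(\Gamma)$ be the index of the image $\overline\Gamma$ of $\Gamma$ in $\operatorname{PSL}_2(\Z)$. A form is \emph{algebraic} if its Fourier coefficients lie in a number field. The $j$-invariant is then algebraic at its poles in $\fH$.

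Let $f=\sum a_nq^{n/N}$ be an algebraic form of weight $k\ge2$ on $\Gamma(N)$. A pole $z\in\fH$ is \emph{residual} if $\operatorname{Res}_z\tau^mf(\tau)\ne0$ for some $0\le m\le k-2$; equivalently, if $f$ is not $\partial^{k-1}$ of a meromorphic function near $z$. Every pole of order less than $k$ is residual. The set $S(f)$ of residual poles does not change when an exact form is added to $f$.

We say that a prime $p$ \emph{obstructs} $f$ if $a_{pn}/p$ fails to be $p$-integral for some $n\in\Z$, and we put
$$
\delta(f)=\liminf_{x\to\infty}\frac1x\sum_{\substack{p\le x\\p\text{ obstructs }f}}\log p.
$$
Thus $\delta(f)=0$ when $f$ is magnetic.

Poles will be weighted by the Eisenstein series
$$
H(z)=\sum_{\gamma\in\langle T\rangle\backslash\operatorname{PSL}_2(\Z)}(\Im\gamma z)^2
=\frac1{2\zeta(4)}\sum_{(m,n)\ne(0,0)}\frac{(\Im z)^2}{|mz+n|^4}\ge\frac34.
$$
If $j(z)$ is algebraic, let $\overline H(z)$ be the mean of $H(z')$ as $j(z')$ runs through the conjugates of $j(z)$. For a finite union $Z$ of $\Gamma$-orbits of such points, set
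$$
\rho(Z)=\frac1{\mu(\Gamma)}\sum_{z\in\Gamma\backslash Z}\frac{\overline H(z)}{|\overline\Gamma_z|},
$$
where $\overline\Gamma_z$ is the stabiliser. This density does not depend on the choice of $\Gamma$, and $\rho(\gamma Z)=\rho(Z)$ for $\gamma\in\SL_2(\Z)$.

\begin{theorem}
\label{th1}
There is an absolute constant $c_0>0$ with the following property. Let $f$ be an algebraic form of weight $k\ge2$ on $\Gamma(N)$ that is not exact, and suppose that $j(z)$ is an algebraic integer for all $z\in S(f)$. Then
$$
\rho(S(f))+N\delta(f)\ge c_0k^{-8}.
$$
\end{theorem}

In words, a form must pay either with poles or with denominators in its anti-derivative. The proof occupies Sections~\ref{sec:odd}--\ref{sec:proof}. We first draw the consequences.

\begin{theorem}
\label{th2}
Let $f$ be a non-exact magnetic form of weight $k$ on $\Gamma$ whose residual poles are CM points.
\begin{itemize}
\item[(a)] Inequality \eqref{main} holds with $\mu=\mu(\Gamma)$ and the sum taken over $\Gamma\backslash S(f)$.
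\item[(b)] Given $k$ and $B$, only finitely many congruence subgroups $\Gamma$ carry such a form with $|\Gamma\backslash S(f)|\le B$ and with coefficients in a field of degree at most $B$. Modulo exact forms, all these forms together span a space of finite dimension.
\end{itemize}
\end{theorem}

\begin{proof}
A singular modulus $j(z)$ of discriminant $d$ is an algebraic integer. Its conjugates correspond to the $h(d)$ classes of primitive positive definite quadratic forms $[a,b,c]$ of discriminant $d$, and the root of $[a,b,c]$ has imaginary part $\sqrt{|d|}/(2a)$. The congruence $b^2\equiv d\bmod4a$ has $O(a^{2/3})$ solutions, uniformly in $d$. Therefore
$$
h(d)\overline H(z)\ll|d|\sum_{a\ge1}a^{-4/3}\ll|d|,
$$
and (a) follows from Theorem~\ref{th1}.

In (b), the automorphisms of $\CC$ that fix the coefficients of $f$ permute the set $j(S(f))$; see the start of Section~\ref{sec:odd}. Hence $h(d_z)\le B^2$, which by Heilbronn's theorem leaves finitely many discriminants. Now (a) bounds $\mu(\Gamma)$, and $\SL_2(\Z)$ has finitely many subgroups of each index. Finally, fix $\Gamma$ and a finite set of admissible residual poles. A form is then determined, up to an exact one, by its residues and by its period polynomials on a finite set of generators of $\Gamma$.
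\end{proof}

\section{Magnetic forms of prime level}
\label{sec:prime}

In this section $k=4$ and $N$ is an odd prime, so that $\mu(\Gamma_0(N))=N+1$.

The level one form $F_4=E_4\Delta/E_6^2$ is magnetic \cite{PZ} and has double poles where $j=1728$. Let $\mathcal P$ be the set of points of $X_0(N)$ with $j=1728$; there are at least $(N+1)/2$ of them. Call $u\colon\mathcal P\to\Q$ a \emph{magnetic pattern} if some magnetic form on $\Gamma_0(N)$ has the same principal part as $u(z)F_4$ at every $z\in\mathcal P$, and no other poles in $\fH$.

\begin{theorem}
\label{th3}
The dimension of the space of magnetic patterns is bounded independently of $N$.
\end{theorem}

\begin{proof}
By the theory of complex multiplication, $\operatorname{Gal}(\overline\Q/\Q(i))$ acts on $\mathcal P$ through the cyclic group $C=\operatorname{Pic}\Z[Ni]$. It fixes the elliptic points, of which there are at most two, and $C$ permutes the other points simply transitively. Conjugates of magnetic forms are magnetic, and $F_4$ has rational coefficients. So the magnetic patterns form a submodule of the sum of $\Q[C]$ and at most two trivial modules.

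Suppose that this submodule contains the constituent $\Q(\zeta_n)$ of $\Q[C]$, where $n>1$. Then it contains the pull-back to $C$ of the non-zero element
$$
\prod_{p\mid n}(1-x^{n/p})\in\Q[x]/(x^n-1)=\Q[C/C^n],
$$
because this polynomial vanishes at the imprimitive $n$th roots of unity. The resulting pattern is supported on at most $2^{\omega(n)}(N+1)/n$ points, where $\omega(n)$ counts the prime divisors of $n$. By \eqref{main}, the ratio $2^{\omega(n)}/n$ is bounded away from zero. Hence $n$ is bounded.
\end{proof}

We turn to poles at Heegner points. For $d<0$ and $r\bmod 2N$ with $d\equiv r^2\bmod4N$, let
$$
f_{d,r}(\tau)=\frac{|d|^{3/2}}{\pi^2}\sum_{\substack{b^2-4Nac=d\\b\equiv r\bmod2N}}\frac{\operatorname{sgn}a}{(Na\tau^2+b\tau+c)^2}.
$$
Let $\mathcal X$ be the space of finitely supported families of rational numbers $\xi(d,r)=-\xi(d,-r)$, and put $f_\xi=\sum\xi(d,r)f_{d,r}$. We call $\xi$ \emph{magnetic} if some magnetic form on $\Gamma_0(N)$ differs from $f_\xi$ by a form holomorphic in $\fH$.

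We call $\xi$ \emph{principal} if it is the principal part of a weakly holomorphic vector-valued form $\sum_{d,r}\xi(d,r)q^{d/4N}\mathfrak e_r$ of weight $-\frac12$ for the Weil representation attached to $\Z/2N\Z$. By \cite[Theorem~3.1]{Bo}, this happens if and only if
\begin{equation}
\sum_{d<0,\,r}\xi(d,r)\,C_\varphi(d,r)=0\qquad\text{for all }\varphi\in J^{\mathrm{cusp}}_{3,N},
\label{dual}
\end{equation}
where the $C_\varphi(d,r)$ are the coefficients of the Jacobi cusp form $\varphi$. The coefficients $\xi(d,r)$ with $d\ge0$ are then rational with bounded denominators \cite{Mc}. In this case $f_\xi$ is a regularised theta lift, and by \cite{ABS} it is a non-zero algebraic multiple of
$$
\sum_{n\ge1}n\biggl(\sum_{m\mid n}m^2\xi(m^2,m)\biggr)q^n.
$$
Thus principal families are magnetic. Write $S_4^-(N)$ for the span of the newforms of weight 4 and level $N$ with root number $-1$.

\begin{theorem}
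\label{th4}
There are absolute constants $c_2>0$ and $N_0$ such that the following holds.
\begin{itemize}
\item[(a)] If $\xi\ne0$ and $\sum_{\xi(d,r)\ne0}|d|<c_2N$, then $\xi$ is not magnetic.
\item[(b)] If $N>N_0$ and the newforms in $S_4^-(N)$ form a single Galois orbit, then every magnetic $\xi$ is principal.
\end{itemize}
\end{theorem}

The hypothesis in (b) is expected to hold for 100\% of primes \cite{Ma}, but it is not known to hold for infinitely many.

\begin{proof}
(a) Take $(d,r)$ in the support of $\xi$ with $|d|$ maximal. At the root of the primitive form $Q=[(r^2-d)/4,r,1]$, only $\pm Q$ contribute a singularity to $f_\xi$, and their contributions are equal. So $f_\xi$ has a double pole.

We may assume that $c_2\le1$, so that $N$ divides no $d$ in the support. A pole of $f_{d,r}$ has discriminant $d/e^2$ for some $e$. Above each point of $X(1)$ there are at most two such poles, since a non-degenerate binary form over $\mathbb F_N$ has at most two isotropic lines. Hence $f_{d,r}$ contributes at most $2\sum_e|d|/e^2<4|d|$ to the left-hand side of \eqref{main}, and (a) follows.

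(b) For a prime $p\nmid2N$ we have the familiar relation
\begin{equation}
f_{d,r}|T_p=f_{p^2d,\,pr}+p\Bigl(\frac dp\Bigr)f_{d,r}+p^3f_{d/p^2,\,r/p},
\label{hecke}
\end{equation}
in which the last term is absent unless $p^2\mid d$. Indeed, a form $Q$ of discriminant $p^2d$ is integral on $1$, $1+(\frac dp)$ or $p+1$ overlattices of index $p$, according as $p\nmid Q$, $p\,\|\,Q$ or $p^2\mid Q$.

Relation \eqref{hecke} defines an operator on $\mathcal X$. Under the pairing \eqref{dual} it is adjoint to the Hecke operator on Jacobi forms \cite[\S4]{EZ}. It preserves the subspace of magnetic families, because $T_p$ replaces $a_n$ by $a_{pn}+p^3a_{n/p}$.

The quotient of $\mathcal X$ by the principal families is dual to the rational structure of $J_{3,N}^{\mathrm{cusp}}$, and $J_{3,N}^{\mathrm{cusp}}\cong S_4^-(N)$ as Hecke modules \cite{SZ}. By hypothesis this quotient is simple. So either all magnetic families are principal, or all families are magnetic. To exclude the latter, take $r=\lfloor2\sqrt N\rfloor$ and $d=r^2-4N$. Then $|d|<4\sqrt N$, and for large $N$ part (a) applies to a family supported on $(d,\pm r)$.
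\end{proof}

\section{Properties of the odd part}
\label{sec:odd}

We use the following standard facts \cite{Ka,Sh}. If $f$ is an algebraic form on $\Gamma(N)$, then so is $f|\gamma$ for $\gamma\in\SL_2(\Z)$. Holomorphic algebraic forms have bounded denominators. After multiplying by a power of $\Delta$ and a polynomial in $j$, we see that only finitely many primes occur in the denominators of any algebraic form. The denominators are bounded if $j$ is integral at all its poles in $\fH$.

For $\sigma\in\operatorname{Aut}\CC$, conjugating the coefficients gives a form $f^\sigma$ on $\Gamma(N)$, and $(f|\gamma)^\sigma=f^\sigma|\gamma_\sigma$ for a permutation $\gamma\mapsto\gamma_\sigma$ of $\SL_2(\Z/N\Z)$. The poles of $f$ and of $f^\sigma$ on $X(N)$ correspond under a bijection that takes $j$ to $\sigma(j)$. Residual poles correspond to residual poles, since $\partial^{k-1}$ is an algebraic differential operator: it is a polynomial in the Serre derivative with coefficients in $\Q[E_4,E_6]$.

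\begin{lemma}
\label{lem1}
Let $f$ be an algebraic form of weight $k$ on $\Gamma(N)$.
\begin{itemize}
\item[(a)] There is an algebraic form $F$ on $\Gamma(N)$ such that all poles of $f-\partial^{k-1}F$ in $\fH$ are residual.
\item[(b)] With finitely many exceptions, the same primes obstruct $f$, $f-\partial^{k-1}F$ and each $f|\gamma$ with $\gamma\in\SL_2(\Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) At a non-residual pole, a suitable principal part for $F$ exists. It is found by solving a finite linear system over $\overline\Q$, so it can be taken algebraic. The open modular curve is affine, so these principal parts come from an algebraic form with no other poles in $\fH$. (If $N\le2$, work on $\Gamma(4)$ and average.)

(b) Only the claim about $f|\gamma$ needs proof. Let $p$ be large. We have $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2\bmod p$. Hence the operator
$$
\vartheta=\partial+\frac w{12}\biggl(\frac{E_{p+1}}{E_{p-1}}-E_2\biggr)
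$$
on forms of weight $w$ is congruent to $\partial$ modulo $p$. It raises the weight by 2 and commutes with $\SL_2(\Z)$. Put $f^*=f-E_{p-1}^{-2}\vartheta^{p-1}f$. For every $\gamma$, the expansion of $f^*|\gamma$ is congruent to the part of $f|\gamma$ with indices divisible by $p$. Clear the poles of $f^*$ with a level one form that is a unit in $\Z_{(p)}((q))$. The $q$-expansion principle \cite[\S1.6]{Ka} then shows that $f^*$ is divisible by $p$ at one cusp if and only if it is so at all cusps.
\end{proof}

\begin{lemma}
\label{lem2}
Let $f$ be as in Theorem~\textup{\ref{th1}}, with $\delta(f)<1$. Then there are an even $M\le2N$ and a non-exact algebraic form $g$ of weight $k$ on $\Gamma(M)$ such that
$$
g(\tau+M/2)=-g(\tau),\qquad\delta(g)\le\delta(f),\qquad\rho(Z)\le8\rho(S(f)),
$$
where $Z$ is the set of all poles of $g$ in $\fH$. Moreover, $j$ is integral on $Z$.
\end{lemma}

\begin{proof}
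Let $M$ be the least divisor of $N$ such that $f|\gamma-f$ is exact for all $\gamma\in\Gamma(M)$. Replace $f$ by its average over $\Gamma(N)\backslash\Gamma(M)$. This changes $f$ by an exact form and, by Lemma~\ref{lem1}, does not increase $\delta(f)$. We first arrange that $f(\tau+M/2)-f(\tau)$ is not exact, with $M$ even.

Suppose that $M$ is even. The group $\Gamma(M/2)/\Gamma(M)$ is $\SL_2(\mathbb F_2)$ or the additive group of traceless matrices over $\mathbb F_2$. In both cases it is generated by the $\SL_2(\Z)$-conjugates of $T^{M/2}$. By the minimality of $M$, it suffices to replace $f$ by a suitable $f|\gamma$.

Suppose that $M$ is odd and, for a contradiction, that $f|T^{M/2}-f$ is exact. The group $\Lambda$ generated by $\Gamma(M)$ and $T^{M/2}$ then fixes $f$ modulo exact forms. It contains $T^{M/2}\bigl(\begin{smallmatrix}1&0\\M&1\end{smallmatrix}\bigr)$, whose trace is not an integer, so that no positive power of this element lies in $\Gamma(M)$. Thus $\Lambda$ is not discrete. The Lie algebra of its closure is non-zero and stable under $\Gamma(M)$, so $\Lambda$ is dense in $\SL_2(\mathbb R)$. In particular, the discrete $\Lambda$-invariant set $S(f)$ is empty.

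All constant terms of $f$ vanish, since otherwise $\delta(f)=1$ by Lemma~\ref{lem1}. So the periods of $f$ define a parabolic cohomology class. The Eichler--Shimura isomorphism attaches to it a pair of cusp forms, compatibly with the action of $\SL_2(\Q)$. These cusp forms are $\Lambda$-invariant and hence zero. Then the class vanishes and $f$ is exact, a contradiction.

For odd $M$ we may therefore replace $f(\tau)$ by $f(\tau/2)$ and $M$ by $2M$. The poles move from $z$ to $2z$, where $j$ is still integral. The lattice sum for $H$ gives $H(2z)\le4H(z)$, and conjugation preserves 2-isogenies, so $\overline H(2z)\le4\overline H(z)$. As $z\mapsto2z$ preserves hyperbolic area, $\rho$ grows by a factor of at most 4.

Finally, remove the non-residual poles by Lemma~\ref{lem1} and take $g=f-f|T^{M/2}$.
\end{proof}

From now on we fix $g$, $M$ and $Z$, and we assume that $\rho(Z)\le1$. Put
$$
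\mu=\mu(\Gamma(M)),\qquad t=e^{2\pi i\tau/M},\qquad\theta=t\,\frac{\d}{\d t}=M\partial.
$$
Let $K$ be a number field containing $\zeta_M$, the set $j(Z)$ and the coefficients of all $g|\gamma$, and let $\cO$ be its ring of integers. After scaling, $g|\gamma\in\cO((t))$ for all $\gamma\in\SL_2(\Z)$.

For $\gamma\in\Gamma_0(2)$ we have $\gamma T^{M/2}\gamma^{-1}\equiv T^{M/2}\bmod M$. Hence $g|\gamma$ is an odd series in $t$, and its termwise anti-derivative
$$
G_\gamma=\theta^{-1}(g|\gamma)
$$
has odd denominators. The cusps $\gamma\infty$ with $\gamma\in\Gamma_0(2)$ make up a third of the $\mu/M$ cusps of $\Gamma(M)$. We fix a set $\mathcal C\subset\Gamma_0(2)$ of representatives for them.

Let $L\ge1$, and let $P=(P_{ab})_{0\le a,b<L}$ be a family of holomorphic forms of even weight $w$ on $\Gamma(M)$. For $\gamma\in\mathcal C$, define
\begin{equation}
\Phi_\gamma=\sum_{0\le a,b<L}(P_{ab}|\gamma)\biggl(\frac{E_2^6}{\Delta}\biggr)^a\biggl(\frac{G_\gamma^{12}}{\Delta^{k-2}}\biggr)^b.
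\label{Phi}
\end{equation}
The constants in $O(\,\cdot\,)$ below may depend on $g$, $K$ and $L$, but not on $P$, $w$ or the exponent $s$.

The next lemma rests on an elementary case of Coleman's theorem \cite{Co} that the Eichler integral of a $p$-depleted form is overconvergent; compare \cite[Proposition~4.1]{WYZ}.

\begin{lemma}
\label{lem3}
As $P$ varies subject to $P_{ab}|\gamma\in\cO[[t]]$ for $\gamma\in\mathcal C$, the tuples $(\Phi_\gamma)_{\gamma\in\mathcal C}$ fall into at most $2^{s[K:\Q]R}$ classes modulo $2^s$, where
$$
R=12kL\mu\Bigl(\frac w{12}+4ks\Bigr)+O(1).
$$
\end{lemma}

\begin{proof}
The form $W=(E_4/E_6)^{k-1}$ has weight $2-2k$ and lies in $1+2\Z[[q]]$. Define
$$
g_0=g,\qquad g_{\nu+1}=\tfrac12\bigl(g_\nu-\theta^{k-1}(Wg_\nu)\bigr).
$$
By Bol's identity, each $g_\nu$ is a form of weight $k$ on $\Gamma(M)$, and the recursion commutes with $\SL_2(\Z)$. On odd series $\theta$ is the identity modulo 2. So, by induction, $g_\nu|\gamma$ is odd and lies in $\cO((t))$ for $\gamma\in\mathcal C$. Telescoping and applying $\theta^{-1}$, we find that
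\begin{equation}
G_\gamma\equiv\sum_{\nu<s}2^\nu\,\theta^{k-2}\bigl((Wg_\nu)|\gamma\bigr)\bmod2^s.
\label{approx}
\end{equation}

The poles of $g_\nu$ in $\fH$ lie in $Z'=Z\cup\SL_2(\Z)i$ and have order at most $2k\nu+O(1)$. Its poles at the cusps have order $O(1)$. Modulo $\Gamma(M)$, the set $Z'$ has at most $\frac43\rho(Z)\mu+\frac12\mu<2\mu$ points. In terms of the Serre derivative, the $\nu$th term of \eqref{approx} is a polynomial of degree at most $k-2$ in $E_2$. Its coefficients are the $\gamma$-translates of forms that do not depend on $\gamma$ and obey the same bounds on poles.

Substitute \eqref{approx} in \eqref{Phi}, expand the powers, and discard the products in which the indices $\nu$ add up to $s$ or more. This leaves
$$
\Phi_\gamma\equiv\sum_{0\le e<12kL}E_2^e\,(F_e|\gamma)\bmod2^s,
$$
with right-hand side in $\cO((t))$. Here $F_e$ is a form of weight $w-2e$ on $\Gamma(M)$, independent of $\gamma$. Its poles have order at most $2ks+O(1)$ on $Z'$ and $O(1)$ at the cusps, so it lies in a fixed space of dimension at most $w\mu/12+4ks\mu+O(1)$.

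The tuples of right-hand sides therefore lie in a complex vector space of dimension at most $R$. The elements of that space with coefficients in $\cO$ form a free $\Z$-module of rank at most $[K:\Q]R$, and the lemma follows.
\end{proof}

\section{Fourier coefficients in the presence of poles}
\label{sec:poles}

The series $\Phi_\gamma$ converges only above the highest pole of $g|\gamma$. Its \emph{leading} coefficient, however, can be estimated on a contour that passes between the poles.

Let $Y$ be the set of poles in $\fH$ of a form on $\Gamma(M)$, and let $\eta>0$. Put
\begin{gather*}
\beta(Y)=\frac1M\sum_{z\in Y\bmod M}(\Im z)^2,\\
\Omega=\{\tau:\Im\tau\ge\eta,\ |\tau-\Re z|\ge2\Im z\text{ for all }z\in Y\}.
\end{gather*}
The region $\Omega$ misses $Y$, and consists of the points on or above the graph of a continuous $M$-periodic function. Its image in the $t$-plane, with $0$ added, is compact and star-shaped.

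\begin{lemma}
\label{lem4}
Let $\Phi=\kappa t^n+O(t^{n+1})$, with $n\ge0$, be holomorphic and $M$-periodic near $\Omega$. Then
$$
\log|\kappa|\le\max_{\partial\Omega}\log|\Phi|+\frac{2\pi n}M\bigl(\eta+4\pi\beta(Y)\bigr).
$$
\end{lemma}

\begin{proof}
The function
$$
v(\tau)=\eta+\sum_{\substack{z\in Y\\2\Im z\ge\eta}}\frac{4(\Im z)^2\,\Im\tau}{|\tau-\Re z|^2}
$$
is harmonic and $M$-periodic, and $v\ge\Im\tau$ on $\partial\Omega$. We have $\sum_{m\in\Z}y/((x+mM)^2+y^2)\to\pi/M$ as $y\to\infty$. So $v$ extends harmonically to $t=0$, with value at most $\eta+4\pi\beta(Y)$. Now apply the maximum principle to $\log|t^{-n}\Phi|-2\pi nv/M$, which is subharmonic in $t$ and at most $\log|\Phi|$ on $\partial\Omega$.
\end{proof}

For $\gamma\in\SL_2(\Z)$, let $\beta_\gamma$ be the mean, over the embeddings $\sigma\colon K\to\CC$, of $\beta$ evaluated at the set of poles of $(g|\gamma)^\sigma$. It depends only on the cusp $\gamma\infty$.

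\begin{lemma}
\label{lem5}
The mean of $\beta_\gamma$ over $\gamma\in\mathcal C$ is at most $3\rho(Z)$.
\end{lemma}

\begin{proof}
The group $\overline{\Gamma(M)}$ acts freely on $\fH$. For any $z$, unfolding gives
$$
\sum_{\gamma\in\overline{\Gamma(M)}\backslash\operatorname{PSL}_2(\Z)}\beta\bigl(\gamma^{-1}\Gamma(M)z\bigr)
=\frac1M\sum_{\gamma\in\langle T^M\rangle\backslash\operatorname{PSL}_2(\Z)}(\Im\gamma z)^2=H(z).
$$
Sum this over the inequivalent poles of $g^\sigma$ and average over $\sigma$. Since $(g|\gamma)^\sigma=g^\sigma|\gamma_\sigma$, the mean of $\beta_\gamma$ over all cusps is $\rho(Z)$. The set $\mathcal C$ represents a third of the cusps.
\end{proof}

\section{The differential equation}
\label{sec:DE}

We now bound the orders $n_\gamma=\operatorname{ord}_t\Phi_\gamma$. All the $\Phi_\gamma$ are local solutions of one linear differential equation, whose order is bounded independently of the level. As in Shidlovsky's lemma, the estimate comes from its Wronskian.

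\begin{lemma}
\label{lem6}
If $P\ne0$, then no $\Phi_\gamma$ vanishes identically, and the mean of $n_\gamma$ over $\gamma\in\mathcal C$ is at most $40kL^2Mw+O(1)$.
\end{lemma}

\begin{proof}
Fix $\tau_0\in\fH\setminus Z$. Let $V$ be the space of polynomials of degree at most $k-2$, and let $\mathcal E$ be the space of germs $I$ at $\tau_0$ with $\theta I=Qg$ for some $Q\in V$. It is an extension of $V$ by the constants. An element $\gamma\in\Gamma(M)$, together with a path from $\tau_0$ to $\gamma\tau_0$ avoiding $Z$, acts on $\mathcal E$ by $I\mapsto I\circ\gamma$. It also acts on the polynomials $\ell$ of degree at most 1 by the slash action in weight $-1$. Let $\mathcal G$ be the Zariski closure of the resulting monodromy group.

The group $\mathcal G$ maps onto $\SL_2$. The kernel is an $\SL_2$-stable subspace of $\operatorname{Hom}(V,\CC)$, so it is zero or everything. Suppose that it is zero. Then $\mathcal G\cong\SL_2$, and the extension has an equivariant splitting $Q\mapsto I_Q$. The function
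$$
\sum_{m=0}^{k-2}\binom{k-2}m(-\tau)^{k-2-m}I_{\tau^m}(\tau)
$$
is then single-valued, meromorphic and modular of weight $2-k$. Its $(k-1)$st derivative is a non-zero multiple of $g$, although $g$ is not exact. We conclude that $\mathcal G\cong\SL_2\ltimes\operatorname{Hom}(V,\CC)$. In particular, $\mathcal G$ has no non-trivial characters, and it acts transitively on the pairs $(\ell,I)$ with $\ell\ne0$ and $\theta I=\ell^{k-2}g$.

To such a pair we attach the germ
$$
\Psi_{\ell,I}=\ell^{12kL}\sum_{0\le a,b<L}P_{ab}
\biggl(\frac{(\partial\log(\ell^{12}\Delta))^6}{\Delta}\biggr)^a
\biggl(\frac{I^{12}}{(\ell^{12}\Delta)^{k-2}}\biggr)^b.
$$
Give it the weight $w'=w-12kL$. For $\gamma\in\SL_2(\Z)$, the function $\Psi_{\ell,I}|\gamma$ is the same expression formed from $P|\gamma$, $\ell|\gamma$ and $I\circ\gamma$. Since $\partial\log\Delta=E_2$, each $\Phi_\gamma$ is a continuation of some $\Psi_{\ell,I}|\gamma$, with $\ell|\gamma=1$.

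Write $\ell=u_1\tau+u_2$ and $I(\tau_0)=u_3$. Then $\Psi_{\ell,I}$ is a polynomial in $u_1,u_2,u_3$. It is homogeneous of degree $12kL$ for the weights $1,1,k-2$, and has degree less than $12L$ in $u_3$. So the span $\mathcal V$ of all $\Psi_{\ell,I}$ has dimension
$$
r\le12L(12kL+1)\le160kL^2.
$$

The pairs with $\Psi_{\ell,I}=0$ form a Zariski closed set that is stable under monodromy, and hence under $\mathcal G$. If one $\Phi_\gamma$ vanished, all $\Psi_{\ell,I}$ would therefore vanish. But at any given $\tau$, the two bracketed expressions take all pairs of complex values as $(\ell,I)$ varies. This would force $P=0$, and the first assertion follows.

The monodromy on $\mathcal V$ extends to an algebraic representation of $\mathcal G$, so it has determinant 1. The Wronskian $\mathcal W\ne0$ of a basis of $\mathcal V$ is thus single-valued, and modular of weight $r(w'+r-1)$ on $\Gamma(M)$.

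Near $z\in Z$, the elements of $\mathcal V$ are polynomials in $\log(\tau-z)$ whose coefficients have poles of order $O(1)$. At a cusp they are polynomials in $\log t$ with coefficients of the same kind. So $\mathcal W$ is meromorphic, with $O(1)$ poles counted with multiplicity. For $\gamma\in\mathcal C$ we may compute $\mathcal W|\gamma$ from a basis that contains $\Phi_\gamma$, and this gives $\operatorname{ord}_t(\mathcal W|\gamma)\ge n_\gamma-O(1)$. By the valence formula,
$$
\sum_{\gamma\in\mathcal C}n_\gamma\le\frac{rw\mu}{12}+O(1).
$$
It remains to divide by $|\mathcal C|=\mu/(3M)$.
\end{proof}

\section{The auxiliary function}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th1}}]
We may assume that $\delta(f)<1$ and $\rho(S(f))\le\frac18$, so that the preceding sections apply. For a positive integer $\lambda$, put
$$
L=384k^2\lambda,\qquad A=1000kL^2.
$$
We take the least $\lambda$ for which
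\begin{equation}
\lambda\log2\ge\log(8A^{12})+2\pi+1.
\label{lambda}
\end{equation}
Then $\lambda\ll\log k$, and so $LA\ll k^8$, with absolute implied constants.

Choose holomorphic forms $x_1,\dots,x_\mu$ on $\Gamma(M)$, of a common even weight $w_0$, that are linearly independent over $\CC(j)$ and have all $x_i|\gamma$ in $\cO[[t]]$. They are obtained by clearing the poles and denominators of a basis of the function field of $X(M)$ over $\Q(\zeta_M,j)$. After multiplying them by a fixed power of $\Delta$, we may assume that the series $\Phi_\gamma$ below have no negative powers of $t$. For a large integer $m$, let
$$
P_{ab}=\sum_{i=1}^\mu\sum_{e=0}^m\alpha_{abie}\,x_iE_4^{3e}\Delta^{m-e},\qquad\alpha_{abie}\in\cO.
$$
The weight is $w=12m+w_0$, and there are $\mathcal N=L^2\mu(m+1)$ unknowns.

Apply Lemma~\ref{lem3} with $s=2\lambda m$. For large $m$,
$$
R=12kL\mu m(1+8k\lambda)+O(1)\le\tfrac12\mathcal N.
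$$
Let the coordinates of the $\alpha_{abie}$ in a $\Z$-basis of $\cO$ range from $0$ to $2^{\lambda m}$. This gives more than $2^{s[K:\Q]R}$ families, so two of them lie in the same class. Their difference is a family $P\ne0$ with
\begin{equation}
|\sigma(\alpha_{abie})|=O(2^{\lambda m})\ \text{ for all }\sigma,
\qquad
\Phi_\gamma\equiv0\bmod4^{\lambda m}\ \text{ for all }\gamma\in\mathcal C.
\label{siegel}
\end{equation}

A non-negative quantity exceeds twice its mean at fewer than half of the cusps. By Lemmas~\ref{lem5} and~\ref{lem6}, some $\gamma\in\mathcal C$ therefore satisfies both
$$
\beta_\gamma\le6\rho(Z)\quad\text{and}\quad n_\gamma\le960kL^2Mm+O(1).
$$
Let $\kappa\ne0$ be the leading coefficient of this $\Phi_\gamma$, and put $x=AMm$. For large $m$ we have $n_\gamma\le x$.

We first bound the denominator of $\kappa$. For large $m$, the number $\kappa$ is a polynomial over $\cO$, of degree less than $12L$, in the coefficients of $G_\gamma$ with index at most $x$. Let $D_x$ be the least common denominator of these coefficients; it is odd. A prime $p>\sqrt x$ divides $D_x$ at most once, and only if $p\le x$ and $p$ obstructs $g|\gamma$. The smaller primes contribute $O(\sqrt x\log x)$ to $\log D_x$. By Lemma~\ref{lem1}, we can let $m\to\infty$ along a sequence on which
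$$
\log D_x\le(\delta(g)+o(1))AMm.
$$
By \eqref{siegel}, $D_x^{12L}\kappa/4^{\lambda m}$ is a non-zero algebraic integer.

Next we bound the conjugates of $\kappa$. Apply Lemma~\ref{lem4} to $\Phi_\gamma^\sigma$, with $Y$ the set of poles of $(g|\gamma)^\sigma$ and with $\eta=1/A$. The series $G_\gamma^\sigma$ continues holomorphically to $\Omega$, because the region is star-shaped in $t$. There are finitely many pairs $(\gamma,\sigma)$, so the factors that do not involve $m$ are $O(1)$ on $\partial\Omega$. For $\Im\tau\ge\eta$ we have $|E_4(\tau)|\le E_4(i\eta)\le2A^4$ and $|\Delta(\tau)|\le A^6$. Hence
$$
\max_{\partial\Omega}\log|\Phi_\gamma^\sigma|\le\lambda m\log2+m\log(8A^{12})+o(m).
$$
Averaging over $\sigma$, we obtain
$$
\frac1{[K:\Q]}\sum_\sigma\log|\sigma(\kappa)|
\le m\bigl(\lambda\log2+\log(8A^{12})+2\pi+48\pi^2A\rho(Z)+o(1)\bigr).
$$

The norm of a non-zero algebraic integer is at least 1 in absolute value. So the left-hand side is at least $2\lambda m\log2-12L\log D_x$. Dividing by $m$ and using \eqref{lambda}, we arrive at
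$$
1\le48\pi^2A\,\rho(Z)+12LA\,M\delta(g)\le24LA\bigl(\rho(S(f))+N\delta(f)\bigr),
$$
where the second inequality comes from Lemma~\ref{lem2}. Since $LA\ll k^8$, the theorem is proved.
\end{proof}

\section{Final remarks}

The form $F_4$, regarded as a form on $\Gamma$, has at most $\mu(\Gamma)$ poles, all of discriminant $-4$. So the dependence on $\mu$ in \eqref{main} cannot be improved. The dependence on $k$ is surely not optimal, and we do not know whether the weights $|d_z|/h(d_z)$ can be dropped.

When there are no residual poles, Theorem~\ref{th1} reads $\delta(f)\ge c_0k^{-8}/N$. This degenerate case includes the folklore statement about holomorphic forms. For $f=\Delta$ it is the theorem of \cite{WYZ} with a worse constant.

We have not proved the period conjecture of \cite{BDM}. Theorem~\ref{th2} assumes that the residual poles are CM points, which according to \cite{BDM} should be automatic. Our constants are also too small to say anything about forms with poles at a low level, such as the apparently non-magnetic form on $\Gamma_0(8)$ in \cite[Section~5]{BDM}. For rational combinations of the Heegner forms $f_{d,r}$ at large prime level, Theorem~\ref{th4} reduces the classification to the irreducibility of a space of holomorphic cusp forms.

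\end{document}
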